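\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\bbE}{\mathbb E}\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}\newcommand{\bbR}{\mathbb R}
\newcommand{\bE}{\mathbf E}\newcommand{\bP}{\mathbf P}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\gL}{\Lambda}\newcommand{\gD}{\Delta}\newcommand{\gd}{\delta}
\newcommand{\gb}{\beta}\newcommand{\go}{\omega}\newcommand{\gs}{\sigma}
\newcommand{\gep}{\varepsilon}\newcommand{\ind}{\mathbf 1}
\newcommand{\sfp}{\mathsf p}\newcommand{\ii}{\mathrm i}
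\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\Var}{\mathrm{Var}}\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\dist}{\mathrm{dist}}\newcommand{\dd}{\mathrm d}

\begin{document}

\title[Disordered free field pinning at criticality]{The scaling limit of the disordered lattice free field pinning model at criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the lattice free field on $\bbZ^d$, $d\ge3$, pinned by a quenched IID substrate of arbitrary fixed strength, at its critical point. In a box of side $N$ the interface picks one side of the substrate and rises to height $\sqrt{2\gs^2\log N}$, against $\sqrt{4\gs^2\log N}$ in the delocalized phase ($\gs^2$ is the variance of the free field). Both values were conjectured by Giacomin and Lacoin. Throughout the critical window, whose width is $1/(N\sqrt{\log N})$, the rescaled contact density converges to the solution of
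\[
\gD\log\rho=\rho^2-\theta\rho
\]
that blows up at the boundary, where $\theta$ is the position in the window. For $d=3$ we also obtain the quenched scaling limit of the interface. It is a free field with squared mass $2\rho^2-\theta\rho$ in a random external field, equal to $\rho$ times a white noise. This noise is the scaling limit of the substrate. Its amplitude depends neither on the strength nor on the law of the disorder, and it is absent in the delocalized phase.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Relevant disorder: from the critical exponent to the critical state}
The Harris criterion \cite{Harris} predicts when impurities change a critical exponent. It comes with a stronger belief: when disorder is relevant, the critical system should resemble on large scales a new continuum object, which is still random but has forgotten the strength and the law of the impurities. To test this, one has to sit at the critical point, keep the disorder fixed and compute a scaling limit. Rigorous work on relevant disorder has mostly done one of two other things. It has estimated the free energy, or it has let the disorder vanish with the lattice spacing, as in \cite{CSZ}.

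The pinning of the lattice free field in dimension $d\ge3$, first considered with disorder in \cite{CM}, is a rare case in which the new exponent is known. Giacomin and Lacoin located the critical point and showed that disorder rounds the first order transition of the pure model \cite{GL1}. In \cite{GL2} they found the exact quadratic asymptotics of the free energy and the height of the interface just inside the localized phase. For $d=2$ see \cite{La}.

These results are drawn from the free energy density, so the volume is sent to infinity before the critical point is approached. At the critical point and below it the free energy vanishes, and three questions have remained open there.
\begin{enumerate}
\item How high is the interface? It is conjectured in \cite[Section 1.5.4]{GL2} that the critical height is smaller by a factor $\sqrt2$ than the height in the delocalized phase.
\item Does the interface lie on one side of the substrate \cite[Section 3.3]{CM}?
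\item Are there $O(N^{d-1})$ contacts in a box of side $N$, located near the boundary \cite[Section 2]{GL1}?
\end{enumerate}
We answer all three. We also identify the critical window and, in dimension three, the continuum object that describes the interface in this window.

\subsection{The ingredients: free field and disorder}
Let $d\ge3$, $\gL=\{1,\dots,N-1\}^d$ and $Q=(0,1)^d$. Write $\gD g(x)=\sum_{y\sim x}(g(y)-g(x))$ and $(g,g')=\sum_xg(x)g'(x)$. For a finite set $U$, $G_U$ is the inverse of $-\gD$ with zero boundary condition outside $U$. The Green function of $\bbZ^d$ is $G$, and $\gs^2=G(0,0)$. The centered Gaussian laws with covariances $G_\gL$ and $G$ are $\bP_N$ and $\bP$. With $\cN$ a standard Gaussian variable we set
\[
p(t;\tau)=P(|t+\sqrt\tau\,\cN|\le1),\qquad p(t)=p(t;\gs^2).
\]
The disorder $(\go_x)_{x\in\bbZ^d}$ is IID with law $\bbP$. As in \cite{GL2}, we assume that $\go_x$ is not constant and that $\lambda(s)=\log\bbE e^{s\go_x}$ is finite for every $s\in\bbR$.

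\subsection{The model and its effective equation}
Fix $\gb>0$. For $h\in\bbR$ the pinning measure is
\begin{equation}\label{model}
\frac{\dd\bP_{N,\go}}{\dd\bP_N}(\phi)\propto\exp\Big(\sum_{x\in\gL}(\gb\go_x-\lambda(\gb)+h)\gd_x\Big),\qquad \gd_x=\ind_{[-1,1]}(\phi(x)).
\end{equation}
Its critical point is $h=0$ \cite{GL1}. We use the notation
\[
\xi_x=e^{\gb\go_x-\lambda(\gb)+h}-1,\qquad b=-\bbE\xi_x=1-e^h,
\]
\[
v=\Var\big(e^{\gb\go_x-\lambda(\gb)}\big),\qquad \alpha_N=\frac{\gs}{N\sqrt{2v\log N}},
\]
and we consider two regimes:
\begin{itemize}
\item[(C)] the \emph{critical window}: $h=\theta v\alpha_N$ with $\theta\in\bbR$ fixed, the critical point being $\theta=0$;
\item[(D)] the \emph{delocalized phase}: $h<0$ fixed.
\end{itemize}

The function $V(q)=-\bbE\log(1+q\xi_x)$ is smooth and strictly convex on $[0,1)$, with $V'(q)=b+q\,\bbE\xi_x^2+O(q^2)$. Let $p_\star$ be its minimizer. If $h\le0$ then $p_\star=0$ and we set $t_\star=\infty$. If $\theta>0$ then $p_\star\sim\theta\alpha_N$ and we define $t_\star>0$ by $p(t_\star)=p_\star$. For a large constant $t_0$, the function
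\[
f(t)=-V'(p(t))\,p'(t),\qquad t_0\le t\le t_\star,
\]
is non-negative, decreasing and convex. We extend it to $\bbR$ by its tangent lines. Since $f$ is decreasing, the problem
\begin{equation}\label{profile}
-\gD u_N=f(u_N)\ \text{ in }\gL,\qquad u_N=0\ \text{ outside }\gL
\end{equation}
obeys the comparison principle and has a unique solution. Its continuum counterpart is the problem of finding a positive function $\rho\ge\theta$ with
\begin{equation}\label{rho}
\gD\log\rho=\rho^2-\theta\rho\ \text{ in }Q,\qquad \rho(z)\to\infty\ \text{ as }z\to\partial Q.
\end{equation}
This has a unique solution $\rho_\theta$, and $\rho_\theta(z)\asymp1/\dist(z,\partial Q)$ (Lemma \ref{PDE}). For $\theta=0$ it is Liouville's equation.

\subsection{The main results}
Let $r(x)$ be the $\ell^\infty$ distance from $x$ to $\gL^c$, and let $\varsigma$ be the sign of $\sum_x\phi(x)$. By symmetry $\varsigma$ is a fair coin under $\bP_{N,\go}$. We write $Nz$ for a lattice point closest to it.

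\begin{theorem}\label{main1}
Let $d\ge3$ and $\gb>0$, in regime {\rm(C)} or {\rm(D)}. For every $\gep\in(0,1)$ there is $c>0$ such that, $\bbP$-almost surely as $N\to\infty$, and uniformly over the sites $x$ with $r(x)\ge N^\gep$:
\begin{enumerate}
\item[(i)] $\bP_{N,\go}(\gd_x=1)=e^{\gb\go_x-\lambda(\gb)+h}\,p(u_N(x))\,(1+O(N^{-c}))$;
\item[(ii)] under $\bP_{N,\go}$, the finite dimensional laws of $(\varsigma\phi(x+y)-u_N(x))_{y\in\bbZ^d}$ converge to those of $\bP$.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(iii)] Locally uniformly in $z\in Q$,
\begin{align*}
p(u_N(Nz))&\sim\frac{\gs\,\rho_\theta(z)}{N\sqrt{2v\log N}},& u_N(Nz)&\sim\sqrt{2\gs^2\log N}&&\text{in {\rm(C)}},\\
p(u_N(Nz))&\sim\frac{\gs^2\rho_0(z)^2}{2bN^2\log N},& u_N(Nz)&\sim\sqrt{4\gs^2\log N}&&\text{in {\rm(D)}}.
\end{align*}
\item[(iv)] For $h=0$, $\bbE\bE_{N,\go}\sum_{x\in\gL}\gd_x\asymp N^{d-1}\sqrt{\log N}$. In {\rm(D)}, $\bbE\bE_{N,\go}\sum_{r(x)\ge k}\gd_x\le CN^{d-1}/k$ for every $k\ge1$.
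\end{enumerate}
\end{theorem}

So the conjectured heights are correct and the interface picks a side. The answer to the third question is yes for $h<0$ and no for $h=0$.

For the fluctuations, set $M=2\rho_\theta^2-\theta\rho_\theta$ in (C) and $M=2\rho_0^2$ in (D). For $g\in C_c(Q)$, let $\cC g$ be the solution of $(-\gD+M)\cC g=g$ that tends to zero at $\partial Q$. Since $|\cC g|\le C\dist(\cdot,\partial Q)$, the function $\rho_\theta\,\cC g$ is bounded. In dimension three define
\[
X_N(g)=\frac1{N^{5/2}}\sum_{x\in\gL}g\big(\tfrac xN\big)\big(\varsigma\phi(x)-u_N(x)\big),\quad
W_N(k)=\frac1{N^{3/2}}\sum_{x\in\gL}k\big(\tfrac xN\big)\frac{e^{\gb\go_x-\lambda(\gb)}-1}{\sqrt v}.
\]
By the central limit theorem, $W_N$ converges in law to a standard white noise $W$ on $Q$.

\begin{theorem}\label{main2}
Let $d=3$, $\gb>0$ and $g\in C_c(Q)$. In regime {\rm(C)},
\[
\bE_{N,\go}\big[e^{\ii X_N(g)}\big]-\exp\Big(-\ii\,W_N(\rho_\theta\,\cC g)-\frac12\int_Qg\,\cC g\Big)\longrightarrow0\quad\text{in $\bbP$-probability}.
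\]
In regime {\rm(D)} the same holds without the term containing $W_N$.
\end{theorem}

In other words, in the critical window the quenched law of the fluctuation field converges, jointly with the substrate, to the random Gaussian measure formally given by
\begin{equation}\label{limit}
\exp\Big(-\frac12\int_Q\big(|\nabla\varphi|^2+(2\rho_\theta^2-\theta\rho_\theta)\varphi^2\big)-\int_Q\rho_\theta\,\varphi\,\dd W\Big)\,\mathrm D\varphi .
\end{equation}

\subsection{Discussion, related work and plan of the paper}

\subsubsection{The critical state}
Neither $\gb$ nor the law of $\go$ appears in \eqref{limit}. For $\gb=0$ the critical model is the massless free field. Every $\gb>0$ leads to one and the same different limit, in which the sample-to-sample fluctuations are as large as the thermal ones. This is the behavior expected of a disordered fixed point. The constant solution $\rho=\theta$ of the differential equation in \eqref{rho} corresponds to the contact fraction $h/v$ found in \cite{GL2} in the localized phase.

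Here is the heuristic reason for \eqref{limit}. High excursions of the field are almost independent, so a slowly varying height $u$ should have action $\frac12(u,-\gD u)-\sum_x\log(1+\xi_xp(u(x)))$. The minimizer of the mean action solves \eqref{profile}. Around it, the mean of the quadratic term gives the mass and the centered part of the linear term gives the noise. They are of the same order exactly when $p(u)\asymp\alpha_N$.

We do not prove Theorem \ref{main2} for $d\ge4$. The layer along $\partial\gL$, where the contact density is not small, should shift the bulk by $N^{-1+o(1)}$. Only for $d=3$ is this polynomially smaller than the fluctuations, which have size $N^{1-d/2}$.

\subsubsection{Comparison with entropic repulsion}
For the free field above a hard wall, the height $\sqrt{4\gs^2\log N}$ goes back to \cite{BDZ,D}, and a local limit like Theorem \ref{main1}(ii) to \cite{DG}. Random walls and random conductances are treated in \cite{BG,CP}, and the planar field conditioned to avoid an interval, with its choice of sign, in \cite{KS}. In \eqref{model} there is no wall. At $h=0$ every site has mean weight one, and the whole repulsion is a second order effect of the disorder. The measure is not log-concave. Also, the boundary layer contributes to the logarithm of the partition function a term of order $N^{d-1}$ that we cannot compute, while the bulk is decided at order $N^{d-2}$. For one dimensional pinning, paths in the delocalized phase are studied in \cite{AZ}.

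\subsubsection{Sketch of the proofs and organization}
The starting point, in Section \ref{sec:mono}, is an exact monotonicity. For $h\le0$, if the disorder is switched on one site at a time, the quenched probability of any decreasing event of $|\phi|$ is a supermartingale. This rests on the FKG inequality for $|\phi|$, which is known \cite{LO,GPPS}. It lets us erase the boundary layer, and also dig a hole around a given site in which the field is exactly Gaussian.

In Section \ref{sec:meso} we compute the partition function of systems without boundary layer up to a factor $\exp(N^{d-2-c})$. The change of measure $\prod_x(1+q_x\xi_x)^{-1}$ is a space dependent version of the one in \cite[Section 2]{GL2}, and a decomposition into a finite range field and a small field is also used there. Section \ref{sec:micro} descends to single sites and proves Theorem \ref{main1}. The case $\theta>0$ is reached by showing, in finitely many steps in $\theta$, that the monotonicity persists with overwhelming probability.

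Section \ref{sec:CLT} proves Theorem \ref{main2}. Gaussian integration by parts in $\phi$, as in Stein's method, and a cavity expansion in $\go$, as for spin glasses \cite{T}, give a closed linear system for several replicas. The analysis of \eqref{profile} is in the appendix.

\section{Monotonicity: the disorder acts as a repulsion}\label{sec:mono}

\subsection{Conventions}
Constants may depend on $d,\gb,\gep$, the law of $\go$, and $\theta$ in (C) or $h$ in (D). A quantity is \emph{negligible} if it is $O(N^{-K})$ for every $K$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. As in random matrix theory, $X\prec Y$ or $X=O_\prec(Y)$ means that for every $\gep'>0$ we have $|X|\le N^{\gep'}Y$ w.o.p. All such statements are uniform in the sites and deterministic sets involved. Our moment assumption gives $\max_{x\in\gL}(1+\xi_x)^{\pm1}\prec1$.

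Let $B_j(x)=\{y:|y-x|_\infty<j\}$, let $\mu_j$ be the exit law of the simple random walk from $B_j(0)$, and set $H_jg(x)=\sum_z\mu_j(z)g(x+z)$. Then
\begin{equation}\label{mvp}
g(x)-H_jg(x)=\sum_yG_{B_j(x)}(x,y)(-\gD g)(y).
\end{equation}
We use standard random walk estimates \cite{LL} freely. Among them are $G(0,y)\asymp(1+|y|)^{2-d}$, $\mu_j\le Cj^{1-d}$, $G\mu_j\le Cj^{2-d}$, the Harnack inequality and interior gradient estimates. Also $\gs_j^2:=G_{B_j(0)}(0,0)=\gs^2-O(j^{2-d})$.

A \emph{system} is a triple $(U,m,S)$, where $S\subset U$ are finite and $m=G_U\mathsf f$ for some $\mathsf f\ge0$. Non-negative constants on $U$ are of this form. Let $\bP_U^m$ be the Gaussian law with mean $m$ and covariance $G_U$, and set
\[
\cW_S=\prod_{y\in S}(1+\xi_y\gd_y),\quad \la F\ra_S=\frac{\bE^m_U[F\cW_S]}{\bE^m_U[\cW_S]},\quad \nu_S=\bbE\la\cdot\ra_S,\quad \pi^S_y=\la\gd_y\ra_S.
\]
The \emph{profile} of the system is the solution of $u=m+G_U(\ind_Sf(u))$. By Markov's inequality, a $\nu_S$-negligible event $E$ satisfies $\la\ind_E\ra_S\le N^{-K}$ w.o.p., for every $K$.

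\subsection{Correlation inequalities}

\begin{lemma}\label{FKG}
Fix $\go$. Under $\la\cdot\ra_S$ the field $|\phi|$ is positively associated. The expectation of an increasing function of $|\phi|$, or of $\cosh(k,\phi)$ with $k\ge0$, is non-decreasing in $\mathsf f$ and non-increasing in $h$. If $U'\subset U$, it is at least as large in $(U,m,S)$ as in $(U',0,S\cap U')$.
\end{lemma}

\begin{proof}
We recall the argument of \cite{LO}. The density of $t=|\phi|$ is a product of one-site factors times the Ising partition function
\[
\sum_{s\in\{\pm1\}^U}\exp\Big(\sum_{\{x,y\}\subset U,\ x\sim y}J_{xy}t_xt_ys_xs_y+\sum_x\mathsf f_xt_xs_x\Big),\qquad J\equiv1 .
\]
By the Griffiths inequalities \cite[Chapter 3]{FV}, the logarithm of this sum has non-negative mixed second derivatives in the variables $(t,J,\mathsf f)$. So $t$ satisfies the FKG lattice condition, and raising $J$ or $\mathsf f$ multiplies its density by an increasing function. Lowering $h$ does the same. The conditional expectation of $\cosh(k,\phi)$ given $t$ increases with $(t,J,\mathsf f)$, again by Griffiths. For the last claim, set $\mathsf f=0$ and set $J=0$ on the edges leaving $U'$.
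\end{proof}

For $y\notin S$ and any $F$ we have
\begin{equation}\label{insert}
\la F\ra_{S\cup\{y\}}=\la F\ra_S+\frac{\xi_y}{1+\xi_y\pi_y^S}\,\Cov_S(F,\gd_y).
\end{equation}
Call the pair $(U,m)$, with $U\supset\gL$, \emph{repulsive} if $\pi^S_y\ge p_\star$ w.o.p., uniformly in $S\subset\gL$ and $y\in\gL\setminus S$. For $h\le0$ every pair is repulsive.

\begin{lemma}\label{super}
If $(U,m)$ is repulsive, $S\subset S'\subset\gL$ and $E$ is a decreasing event of $|\phi|$, then $\nu_{S'}(E)\le\nu_S(E)$ up to a negligible error. For $h\le0$ there is no error.
\end{lemma}

\begin{proof}
Take $F=\ind_E$ in \eqref{insert}. The covariance does not depend on $\go_y$, and it is non-negative by Lemma \ref{FKG}. The average over $\go_y$ of the prefactor is $-V'(\pi^S_y)$, which is non-positive when $\pi^S_y\ge p_\star$. Now add the sites of $S'\setminus S$ one at a time.
\end{proof}

\subsection{The basic systems}
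The \emph{original system} is $(\gL,0,\gL)$. To treat $\theta>0$ we also need \emph{auxiliary systems}, which a reader interested only in $h\le0$ can ignore. They are defined in regime (C) with $\theta\ge0$. For them $U=\{1-N,\dots,2N-1\}^d$, the set $S\subset\gL$ is arbitrary, and $m$ is the positive constant with $p(m)=\bar\theta\alpha_N$, for some fixed $\bar\theta>\theta$. Since $f(m)\le CN^{-2}(\log N)^{-1/2}$, their profiles satisfy
\begin{equation}\label{auxprofile}
m\le u\le\min\big(t_\star,\ m+C(\log N)^{-1/2}\big).
\end{equation}
We call the original and the auxiliary systems \emph{basic}. For a basic system, $r=r(x)$ is the distance from $x\in\gL$ to $U^c$, and $\sfp=p(u(x))$. By Lemma \ref{PDE} and \eqref{auxprofile}, for large $r$,
\begin{equation}\label{psize}
\sfp\ge r^{-3},\qquad \sfp^2+|b|\sfp\le Cr^{-2},\qquad 0\le f(u(x))\le Cr^{-2}.
\end{equation}
For the pair $(U,m)$ of a basic system and any $S'\subset\gL$,
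\begin{equation}\label{apriori}
\max_U|\phi|\le2\log N\quad\text{w.o.p. under }\nu_{S'}.
\end{equation}
Indeed, to bound $\nu_{S'}[\cosh t\phi(y)]$ we may by Lemma \ref{FKG} assume $m=\log N$ and $h\le0$. Then $\bE^m_U\cW_{S'}\ge\bP^m_U(\text{no contact})\ge1/2$ and $\bbE\cW_{S'}\le1$. So $\nu_{S'}[\cosh t\phi(y)]\le2e^{t\log N+t^2\gs^2/2}$ for $t\ge0$. By Cauchy--Schwarz, this bound also lets us discard negligible events when we integrate polynomials in $\phi$.

\section{Proof of Theorem \ref{main1}: the height on mesoscopic scales}\label{sec:meso}

\begin{proposition}\label{meso}
There are $\eta,c>0$, depending only on $d$, with the following property. Let $(U,m,S)$ be a basic system with profile $u$, let $x\in\gL$ satisfy $r=r(x)\ge N^\gep$, and set $R=4\lfloor r^{1-\eta}\rfloor$. Then there is a set $S^-\subset S\setminus B_R(x)$ such that
\begin{align}
|H_R\phi(x)|&\ge u(x)-r^{-c}\quad\text{w.o.p. under }\nu_{S^-},\label{mesolow}\\
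|H_{R/4}\phi(x)|&\le u(x)+r^{-c}\quad\text{w.o.p. under }\nu_{S}.\label{mesoup}
\end{align}
\end{proposition}

The proof takes four steps. It does not use repulsivity.

\subsection{Step 1: two comparison systems}
We define a \emph{lower} and an \emph{upper} system, with profiles $u^-$ and $u^+$. For an auxiliary system they are $(U,m,S\setminus B_R(x))$ and the system itself. For the original system let $T=r^{1+\eta}$.
\begin{itemize}
\item The lower system is $(\gL,0,S^-)$, with $S^-=\{y\in B_T(x)\setminus B_R(x):r(y)\ge R\}$.
\item The upper system is $(U^+,m^+,\gL)$, with $U^+=\{1-R,\dots,N+R-1\}^d$. Here $m^+(y)$ is $\log N$ times the probability that the walk from $y$ hits $\gL\setminus B_T(x)$ before leaving $U^+$. If $T\ge N$ then $m^+=0$. If $T<N$ we replace $h$ by $\min(h,0)$ in this system.
\end{itemize}
In all cases the disorder is at distance at least $R$ from the boundary.

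\begin{lemma}\label{compare}
For $\eta\le1/2$ and $N$ large, $u^-(x)\ge u(x)-r^{-\eta/2}$ and $u^+(x)\le u(x)+r^{-\eta/2}$. Moreover there is $c_0=c_0(d)\in(0,1)$ such that in each comparison system, with disordered set $S^\pm$, the functions $q=p(u^\pm)$ and $a=\ind_{S^\pm}f(u^\pm)$ satisfy
\begin{equation}\label{regular}
\begin{gathered}
0\le u^\pm\le2\log N,\qquad a\ge0,\qquad\max_{S^\pm}q\le r^{-c_0},\\
\sum_{S^\pm}(a+|b|q+q^2)\le\Sigma:=r^{d-2+(d+1)\eta}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
For auxiliary systems everything follows from \eqref{auxprofile} and from $0\le u-u^-\le G_U(\ind_{B_R(x)}f(u))\le CR^2N^{-2}$. Consider the original system. Let $M_N=-f'(u_N)$ and let $\Theta$ be the barrier of Lemma \ref{PDE}(ii).

The difference $w=u_N-u^-$ lies in $[0,\log N]$. By convexity of $f$, $(-\gD+M_N)w\le0$ on $S^-$. On $B_R(x)$ this quantity is at most $Cr^{-2}\log N$. The maximum principle on $S^-\cup B_R(x)$ gives
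\[
w(x)\le C\log N\big(R^{0.6}\Theta(x)+P_x(\text{leave $B_T(x)$ before }\gL)+r^{-2}G\ind_{B_R(x)}(x)\big).
\]
The three terms are $O((R/r)^{0.6})$, $O(r/T)$ and $O(R^2/r^2)$.

Next let $\tilde u$ solve \eqref{profile} in $U^+$. Then $u^+\le m^+ +\tilde u$ and $m^+(x)\le C(r/T)\log N$. On $\gL$ the difference $w=\tilde u-u_N$ satisfies $(-\gD-f'(\tilde u))w\le0$. So the barrier for $U^+$ gives $w(x)\le C(R/r)^{0.6}\log N$. If $h$ was replaced by $0$, then $r^{1+\eta}<N$, and by Lemma \ref{PDE}(i) this changed $u_N(x)$ by $O(r^{-\eta}\log N)$.

The first two properties in \eqref{regular} follow by comparison. For the others, drop the superscripts. Let $e_K$ be the equilibrium measure of a set $K$ in $U$, and let $y$ minimize $u$ on $S$. Since $u$ is superharmonic, $u\ge u(y)G_Ue_S$, with equality at $y$. Hence
\[
\max_Sa=f(u(y))\le-\gD u(y)\le u(y)e_S(y).
\]
The site $y$ belongs to a cube of side $R$ contained in $S$. A walk from $y$ hits this cube with probability bounded below at each dyadic scale up to $R$. So $e_S(y)\le CR^{-c}$ with $c=c(d)$. Also $|b|q+q^2\le C(a+N^{-2}\ind_{h>0})$ on $S$. This proves the bound on $q$.

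Finally, with $K=S\cap B_T(x)$,
\[
\sum_Ka\le(G_Ua,e_K)\le2\log N\sum e_K\le CT^{d-1}R^{-1}\log N.
\]
The set $S\setminus K$ is non-empty only in the upper system with $T<N$. There $h\le0$ and $u\ge\log N$ on $S\setminus K$, so its contribution is negligible.
\end{proof}

Until the end of the section, $(U,m,S)$ is a comparison system and $u=m+G_Ua$ is its profile. We write $H_R\phi(x)$ for a lower system, and $H_{R/4}\phi(x)$ for an upper one, as $(\mu,\phi)$. Set
\[
c_1=\frac{c_0}{2000d},\qquad D=\lfloor r^{20c_1}\rfloor,\qquad t=r^{d-2-c_1},\qquad\cE=r^{d-2-2c_1},
\]
and take $\eta$ much smaller than $c_1$. Then $D^{-1/5}\Sigma$ and $\Sigma^{1/2}$ are smaller than $\cE$ by a power of $r$.

The matrix $\Pi=1+\gD/(4d)$ on $U$ is positive semi-definite with non-negative entries, and $G_U=\frac1{4d}\sum_{k\ge0}\Pi^k$. We split the sum at $k=D$ as $G_U=G'+G''$. Accordingly
\[
\phi=m+\psi+\bar\psi ,
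\]
where $\psi$ and $\bar\psi$ are independent with covariances $G'$ and $G''$. Restrictions of $\psi$ to sets at distance at least $D$ are independent. Moreover $G''(y,y)\le CD^{-1/2}$ everywhere, and $G'(y,y)=\gs^2-O(D^{-1/2})$ on $S$. Finally set
\[
Z(F)=\bE^m_U[F\cW_S],\qquad Y=\prod_{y\in S}(1+q_y\xi_y).
\]

\subsection{Step 2: upper bound on the partition function}

\begin{lemma}\label{upperZ}
With the sign $+$ for an upper system and $-$ for a lower one,
\[
\log\bbE\big[Z(e^{\pm t|(\mu,\phi)|})/Y\big]\le-\tfrac12(a,G_Ua)\pm t(\mu,u)+Ct^2R^{2-d}+C\cE .
\]
\end{lemma}

\begin{proof}
Write $V'_y=V'(q_y)\ge0$, so that $a_y=V'_y|p'(u(y))|$. We have
\[
\bbE\,\frac{1+\xi_y\gd_y}{1+q_y\xi_y}=1+(q_y-\gd_y)V'_y\le e^{q_yV'_y}(1-b_y\gd_y),\qquad b_y=\frac{V'_y}{1+q_yV'_y}\in[0,1).
\]
Condition on $\bar\psi$ and let $P_y$ be the conditional mean of $\gd_y$. For large $u_0$, the tangent to $p$ at $u_0$ lies below $p$ on all of $[0,\infty)$. So
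\[
\tau_y:=\big[q_y+p'(u(y))\big(|m+\bar\psi|(y)-u(y)\big)\big]_+\le p\big((m+\bar\psi)(y)\big).
\]
If $\tau_y>0$ then $|m+\bar\psi|(y)\le3\log N$, and therefore $P_y\ge(1-D^{-1/3})\tau_y$. Multiply each $\gd_y$ by an independent Bernoulli variable, of parameter at most $b_y$, to obtain an indicator $I_y$ with mean
\[
\iota_y=b_y(1-D^{-1/3})\tau_y\le3a_y\log N .
\]
By \eqref{hyper}, $E[I_yI_z]\le(\iota_y\iota_z)^{0.74}$ for $y\ne z$. Since $\iota_y\le r^{-c_0/2}$, Suen's inequality \eqref{suen} gives
\[
\bE_\psi\prod_{y\in S}(1-b_y\gd_y)\le P(\text{all }I_y=0)\le\exp\Big(-\sum\iota_y+CD^d\sum\iota_y^{1.48}\Big)\le e^{-\sum\iota_y+\cE}.
\]
The variance of $(\mu,\psi)$ is at most $CDR^{1-d}$. So the event $t|(\mu,\psi)|>\cE$ contributes at most $\exp(-r^{d-3/2})\le e^{-\sum\iota_y}$ to the expectation of $e^{t|(\mu,\psi)|}$. Inserting this factor in the last display thus costs at most $2e^\cE$. Furthermore
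\[
\iota_y\ge q_yV'_y-a_y\big(|m+\bar\psi|(y)-u(y)\big)-CD^{-1/3}a_y\log N.
\]
Altogether, the quantity to be estimated is at most
\begin{equation}\label{gaussmax}
C\cE-(a,u)+\log\bE\exp\big((a,|m+\bar\psi|)\pm t|(\mu,m+\bar\psi)|\big).
\end{equation}

We bound the last exponent by a maximum of linear forms $(k,m+\bar\psi)$. Here $k=sa\pm s'(s)t\mu$, the pattern $s$ runs over $\{\pm1\}^S$, and $s'\in\{\pm1\}$. For the sign $+$ we include both values of $s'$. For the sign $-$ we may choose $s'$ as any function of $s$. Let $J(k)=(k,m)+\frac12(k,G_Uk)$. By Vitale's inequality \eqref{vitale}, the logarithm in \eqref{gaussmax} is at most
\[
\max_kJ(k)+(a+t\mu,\bE|\bar\psi|)\le\max_kJ(k)+\cE.
\]
Since $J(a\pm t\mu)-(a,u)=-\frac12(a,G_Ua)\pm t(\mu,u)+\frac{t^2}2(\mu,G_U\mu)$, it remains to show that $J(k)\le J(a\pm t\mu)$.

For the sign $+$ this is clear, because $m$ and $G_U$ have non-negative entries. For the sign $-$, write $a_\pm=a\ind_{\{s=\pm1\}}$. If $s'=1$,
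\[
J(k)=J(a-t\mu)-2\big(a_-,\ m+G_Ua_+-tG_U\mu\big),\qquad tG_U\mu\le Cr^{-c_1+d\eta}.
\]
For an auxiliary system $m\ge1$, so the choice $s'\equiv1$ works.

For the original system $m=0$, and we let $s'$ be the sign of $(s,a)$. As $J$ is even we may assume $s'=1$. Then $\sum a_+\ge\frac12\sum a\ge\frac12(u,e_S)\ge cR^{d-2}$. A Harnack chain of $O(\log(T/R))$ balls gives $G_U\ge r^{2-d-C\eta}$ on $S\times S$, with $C=C(d)$. So $G_Ua_+\ge r^{-C'\eta}\ge tG_U\mu$ on $S$, if $\eta$ is small enough.
\end{proof}

\subsection{Step 3: lower bound on the partition function}
We insert the disorder site by site and must control the contact probability along the way. The next lemma does this, by an induction modeled on the local lemma of Erd\H os and Lov\'asz \cite{EL}.

\begin{lemma}\label{LLL}
Let $(\gd_y)_{y\in S}$ be indicators under a law $P$, independent on sets at distance at least $D$. Let $E_y$ be the event $\sum_{z\in S\cap B_D(y)}\gd_z\le\kappa$. Let $0\le w_y\le D^{1/(8^d\kappa)}$ and $g_y=1-\gd_y+w_y\gd_y\ind_{E_y}$. For $A\subset S$ let $P_A$ have density proportional to $g_A=\prod_{y\in A}g_y$. If $D^{d+1}\max_yP[\gd_y]$ is small enough, then $P_A(E_y^c)\le2DP(E_y^c)$, and for $y\notin A$
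\[
\big|P_A[\gd_y]-P[\gd_y]\big|\le CD^2\sum_{z\in A\cap B_{2D}(y)}\big(P[\gd_y\gd_z]+P[\gd_y]P[\gd_z]\big).
\]
\end{lemma}

\begin{proof}
The box $B_{4D}(y)$ is covered by $8^d$ cubes of side $D$. Hence $g_K\le D$ for every $K\subset B_{4D}(y)$.

We show by induction on $|A|$ that $P[g_A]>0$ and that $P_A(E)\le2DP(E)$ for every $y$ and every event $E$ determined in $B_{2D}(y)$. Let $K=A\cap B_{4D}(y)$ and $A'=A\setminus K$. If $K$ is not empty, the induction hypothesis gives
\[
P_{A'}[g_K]\ge1-\sum_{z\in K}P_{A'}[\gd_z]\ge1/2.
\]
This proves positivity. The bound $P_{A'}[g_K]\ge1/2$ is trivial if $K$ is empty. By independence $P_{A'}[\ind_Eg_K]\le DP_{A'}(E)=DP(E)$, which completes the induction.

Now take instead $K=A\cap B_{2D}(y)$ and $A'=A\setminus K$. Then $P_{A'}[\gd_y]=P[\gd_y]$ and $|g_K-1|\le D\sum_{z\in K}\gd_z$. Apply the previous bound to the numerator and the denominator of $P_A[\gd_y]=P_{A'}[\gd_yg_K]/P_{A'}[g_K]$.
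\end{proof}

\begin{lemma}\label{lowerZ}
We have $\log(Z(1)/Y)\ge-\frac12(a,G_Ua)-C\cE$ w.o.p.
\end{lemma}

\begin{proof}
The event $\Omega=\{\max|\bar\psi|\le D^{-1/5}\}$ is symmetric and has probability at least $1/2$. Shift $\bar\psi$ by $G''a$, restrict to $\Omega$ and use Jensen's inequality. This gives
\begin{equation}\label{jensen}
\log Z(1)\ge-\tfrac12(a,G_Ua)-\log2+\bE\big[\log\bE_\psi\cW_S(u-G'a+\bar\psi+\psi)\,\big|\,\Omega\big].
\end{equation}
Fix $\bar\psi\in\Omega$. Since $G'a\le D\max a\le D^{-1}$, the contact probability at $y$ is now $q_y(1+O(D^{-1/5}\log N))$. By Lemma \ref{few} we can fix $\kappa$ so that $P(E_y^c)\le N^{-d-2}$.

W.o.p. the weights $w_y=1+\xi_y$ satisfy the hypothesis of Lemma \ref{LLL}. Order $S$, and let $\pi_y=P_A[\gd_y]$, where $A$ is the set of predecessors of $y$. If the weight of a predecessor is too large, set $\pi_y=q_y$ instead. Then $\pi_y$ depends only on $\bar\psi$ and on the disorder before $y$. By Lemma \ref{LLL} and \eqref{hyper},
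\[
|\pi_y-q_y|\le\epsilon_y:=CD^{-1/5}q_y\log N+\max_{S\cap B_{2D}(y)}q^{1.4}.
\]
By \eqref{regular}, $\sum_y\epsilon_y(|b|+q_y+\epsilon_y)\prec D^{-1/5}\Sigma$.

Adding the site $y$ multiplies $P[g_A]$ by at least $1+\xi_y\pi_y-w_yP_A(E_y^c)$. Since $\cW_S\ge g_S$, w.o.p. and for all $\bar\psi\in\Omega$,
\[
\log\frac{\bE_\psi\cW_S}Y\ge\sum_y\log\frac{1+\xi_y\pi_y}{1+\xi_yq_y}-1\ge\sum_y(\xi_y+b)(\pi_y-q_y)-\sum_y\epsilon_y\big(|b|+2\xi_y^2\pi_y\big)-1 .
\]
The last sum is $O_\prec(D^{-1/5}\Sigma)$, uniformly in $\bar\psi$. After averaging over $\bar\psi\in\Omega$, the sum before it is a martingale in $\go$. By Burkholder's inequality all its $L^k$ norms are $O((\sum\epsilon_y^2)^{1/2})$, so it is $O_\prec(\Sigma^{1/2})$. Insert this in \eqref{jensen}.
\end{proof}

\subsection{Step 4: proof of Proposition \ref{meso}}
By Lemmas \ref{upperZ} and \ref{lowerZ} and Markov's inequality, w.o.p.
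\[
\la e^{\pm t|(\mu,\phi)|}\ra\le\exp\big(\pm t(\mu,u^\pm)+tr^{-c_1/2}\big)
\]
in the upper and lower system respectively. Since $u^-$ is harmonic in $B_R(x)$ and $u^+$ is superharmonic, $(\mu,u^-)=u^-(x)$ and $(\mu,u^+)\le u^+(x)$. By Lemma \ref{FKG}, $\la\cosh t(\mu,\phi)\ra$ is no larger in the basic system than in the upper one. Chebyshev's inequality and Lemma \ref{compare} now give \eqref{mesolow} and \eqref{mesoup}.\qed

\section{Proof of Theorem \ref{main1}: down to single sites}\label{sec:micro}

Set $\ell=\lfloor N^{\gep_1}\rfloor$, where $\gep_1>0$ is sufficiently small in terms of $\gep$ and $d$. In Steps 1--3, $(U,m,S)$ is a basic system with $(U,m)$ repulsive. We say that $S'$ is \emph{admissible at $x$} if $S\setminus B_R(x)\subset S'\subset S$, with $R$ as in Proposition \ref{meso}.

\subsection{Step 1: lower bound on the height}

\begin{lemma}\label{local}
Let $r(x)\ge N^{\gep}/2$ and let $S'$ be admissible at $x$.
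\begin{enumerate}
\item[(a)] Let $S''$ be admissible and coincide with $S'$ outside $B_{\ell^2}(x)$. Then $\la F\ra_{S'}\prec\la F\ra_{S''}+N^{-K}$ for every $K$ and every $0\le F\le1$. In particular $\nu_{S'}$ and $\nu_{S''}$ have the same negligible events.
\item[(b)] For $j\in\{\ell,\ell^2\}$, $|H_j\phi(x)|\ge u(x)-4\ell^{-1/6}$ w.o.p. under $\nu_{S'}$.
\item[(c)] For $y\in B_\ell(x)$ we have $\pi^{S'}_y\prec\sfp$. If $y\ne x$, also $\la\gd_x\gd_y\ra_{S'}\prec\sfp^{1.48}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_1$ be the event that $B_{\ell^2}(x)$ contains more than $\kappa$ contacts. Let $E_2$ be the event that the average of $|\phi|$ over $B_{\sqrt\ell}(x)$ is at most $u(x)-2\ell^{-1/6}$. Both are decreasing in $|\phi|$.

Under $\nu_{S^-}$, the field in $B_R(x)$ is the harmonic extension of its boundary values plus an independent Dirichlet free field. By \eqref{mesolow}, \eqref{apriori} and the gradient estimate, w.o.p. the extension has constant sign on $B_{\ell^2}(x)$ and modulus at least $u(x)-\ell^{-1}$ there. The average of the Dirichlet field over $B_{\sqrt\ell}(x)$ has variance $O(\ell^{-1/2})$. So $\nu_{S^-}(E_2)$ is negligible. By Lemma \ref{few}, $\nu_{S^-}(E_1)$ is below any prescribed power of $1/N$ if $\kappa$ is large. By Lemma \ref{super} both statements hold for every admissible set.

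(a) The ratio $w=\cW_{S'}/\cW_{S''}$ satisfies $w^{\pm1}\prec1$ uniformly on $E_1^c$, for each fixed $\kappa$. Given $K$ and $K'$, we can choose $\kappa$ so that, with $\bbP$-probability $1-O(N^{-K'})$, the event $E_1$ has probability at most $N^{-K}$ under both quenched measures. Then use $\la F\ind_{E_1^c}\ra_{S'}\le\la Fw\ind_{E_1^c}\ra_{S''}/\la w\ind_{E_1^c}\ra_{S''}$.

(b) By (a) we may assume $S'\cap B_j(x)=\emptyset$. Condition on the field outside $B_j(x)$. Suppose that it is bounded by $2\log N$ and that $|H_j\phi(x)|<u(x)-4\ell^{-1/6}$. The harmonic extension varies by $O(\ell^{-1/2}\log N)$ on $B_{\sqrt\ell}(x)$. Also $E|t+\gs\cN|$ increases with $t\ge0$ and is at most $t+Ce^{-t^2/2\gs^2}$. So the conditional mean of $|\phi|$ on $B_{\sqrt\ell}(x)$ is at most $u(x)-3\ell^{-1/6}$. By Markov's inequality $E_2$ has conditional probability at least $\ell^{-1/6}/u(x)\ge1/N$. As $E_2$ is negligible, so is the event we assumed.

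(c) By (a) we may assume $S'\cap B_{\ell^2}(x)=\emptyset$. By (b), w.o.p. the harmonic extension in $B_{\ell^2}(x)$ has modulus at least $u(x)-5\ell^{-1/6}$ on $B_\ell(x)$. Then the conditional contact probabilities on $B_\ell(x)$ are at most $2\sfp$. For pairs use \eqref{hyper}.
\end{proof}

\subsection{Step 2: upper bound on the height}

\begin{lemma}\label{rigid}
Let $r(x)\ge N^\gep$. There is $c>0$ such that, w.o.p. under $\nu_S$, the numbers $H_j\phi(x)$, $\ell\le j\le R/4$, have a common sign and satisfy $\big||H_j\phi(x)|-u(x)\big|\le N^{-c}$.
\end{lemma}

\begin{proof}
Let $\ell\le j\le j'\le\min(2j,R/4)$ and $B=S\cap B_{j'}(x)$. Set $w=\cW_B/\prod_{y\in B}(1+p_\star\xi_y)$. Then $\bbE w\le1$ for every $\phi$: this is clear for $h\le0$, and for $h>0$ it follows from $V'(p_\star)=0$. Inserting the sites of $B$ in order, we get
\[
\frac1{\la w\ra_{S\setminus B}}=\prod_{y\in B}\frac{1+p_\star\xi_y}{1+\pi_y\xi_y},
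\]
where $\pi_y$ is the contact probability just before $y$ is inserted. The disordered set at that moment is admissible at $y$. So $\pi_y\prec p(u(y))$ by Lemma \ref{local}(c).

The average over $\go_y$ of the factor at $y$ is $1+(\pi_y-p_\star)V'(\pi_y)$, which is $1+O_\prec(r^{-2})$ by \eqref{psize}. Fix $\gep'>0$ and stop the product before the first site where this average exceeds $1+N^{\gep'}r^{-2}$. Markov's inequality shows that w.o.p. $\la w\ra_{S\setminus B}\ge e^{-\Upsilon}$, where $\Upsilon=N^{\gep'}(|B|r^{-2}+1)$. Hence, up to a negligible error, $\nu_S(E)\le e^\Upsilon\nu_{S\setminus B}(E)$ for every event $E$ of the field.

Under $\nu_{S\setminus B}$, $H_j\phi(x)-H_{j'}\phi(x)$ is a centered Gaussian variable of variance $O(j^{2-d})$. Therefore under $\nu_S$ it is $O_\prec(j/r+j^{1-d/2})$. Summing over dyadic scales,
\[
|H_j\phi(x)-H_{R/4}\phi(x)|\prec R/r+\ell^{-1/2}\qquad(\ell\le j\le R/4).
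\]
Combine this with \eqref{mesoup} and Lemma \ref{local}(b).
\end{proof}

\subsection{Step 3: the contact probability}
Remove the sites of $S\cap B_\ell(x)$ one at a time, using \eqref{insert} and Lemma \ref{local}(c). We obtain
\begin{equation}\label{TV}
\big\|\la\cdot\ra_S-\la\cdot\ra_{S\setminus B_\ell(x)}\big\|_{\rm TV}\prec\ell^d\sfp,\qquad
\big|\pi_x^{S\setminus\{x\}}-\pi_x^{S\setminus B_\ell(x)}\big|\prec\ell^d\sfp^{1.48}.
\end{equation}
By the Markov property, $\pi_x^{S\setminus B_\ell(x)}=\la p(H_\ell\phi(x);\gs_\ell^2)\ra_{S\setminus B_\ell(x)}$. So Lemmas \ref{rigid} and \ref{local}(a) give, for some $c>0$ and w.o.p.,
\begin{equation}\label{sharp}
\pi_x^{S\setminus\{x\}}=p(u(x))\,(1+O(N^{-c})).
\end{equation}

\subsection{Step 4: repulsivity in the whole critical window}

\begin{lemma}\label{boot}
In regime {\rm(C)} the pair $(\gL,0)$ is repulsive for every $\theta>0$.
\end{lemma}

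\begin{proof}
Let $(U,m)$ be the auxiliary pair with $\bar\theta=\theta+1$. By Lemma \ref{FKG}, $\pi^S_y$ is at least as large for $(\gL,0)$ as for $(U,m)$. So it suffices to show that $(U,m)$ is repulsive. We keep this pair fixed and let the window parameter $\theta'$ vary in $[0,\theta]$.

We claim that there is $c>0$ such that, uniformly in $S$ and $y\in\gL$, the profile satisfies
\[
\liminf_N\frac{p(u(y))}{\alpha_N}\ge\Psi(\theta'),\qquad\text{where }\Psi(0)=c\ \text{ and }\ \Psi(\theta')=(1+c)\theta'\text{ for }\theta'>0 .
\]
For $\theta'=0$ this follows from \eqref{auxprofile}. For $\theta'>0$, extend $u$ by the value $m$ outside $U$. Then in $U$,
\[
\gD(t_\star-u)=\ind_Sf(u)\le|f'(m)|(t_\star-u)\le CN^{-2}(t_\star-u).
\]
The walk leaves $U$ in mean time $O(N^2)$. So the Feynman--Kac formula and Jensen's inequality give $t_\star-u\ge c'(t_\star-m)$, with $c'$ independent of $\theta'$. Since $p$ is log-concave, $p(u)\ge p(m)^{c'}p_\star^{1-c'}$. The claim follows because $\bar\theta/\theta'\ge1+1/\theta$.

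Suppose that $(U,m)$ is repulsive at $\theta'$. Then \eqref{sharp} applies to every $S\subset\gL$. It shows that $\pi^S_y\ge(\Psi(\theta')-o(1))\alpha_N$ w.o.p. for $y\in\gL\setminus S$. By Lemma \ref{FKG}, $\pi^S_y$ increases with $h$ for every $\go$. Hence $(U,m)$ is repulsive at every parameter in $[\theta',\Psi(\theta'))$. It is repulsive at $0$, and we reach $\theta$ in a number of steps that does not depend on $N$.
\end{proof}

\subsection{Step 5: the sign, and the proof of Theorem \ref{main1}}
Steps 1--3 now apply to the original system in both regimes. Write $\nu=\nu_\gL$.

Let $x\sim x'$ with $r(x)\ge N^\gep$. Without disorder in $B_{\ell^2}(x)$, and given the field outside this box, $H_\ell\phi(x)-H_\ell\phi(x')$ is Gaussian with variance $O(1/\ell)$. W.o.p. its mean is $O(\ell^{-2}\log N)$. By Lemma \ref{local}(a), it is at most $1$ in modulus w.o.p. under $\nu$. So by Lemma \ref{rigid}, $H_\ell\phi$ has one sign on the connected set $\{r\ge N^\gep\}$. Its sum over this set is $\sum_x\phi(x)+O(N^{d-1+\gep}\log N)$. Therefore, w.o.p. under $\nu$,
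\begin{equation}\label{rigidity}
\Big|\sum_x\phi(x)\Big|\ge N^d,\qquad|\varsigma H_j\phi(x)-u_N(x)|\le N^{-c}\quad\text{if }r(x)\ge N^\gep,\ \ell\le j\le R/4 .
\end{equation}

Part (i) of the theorem follows from \eqref{sharp}, the identity $\pi^\gL_x=(1+\xi_x)\pi/(1+\xi_x\pi)$ with $\pi=\pi_x^{\gL\setminus\{x\}}$, and the Borel--Cantelli lemma.

For (ii), by \eqref{TV} we may remove the disorder in $B_\ell(x)$. By \eqref{rigidity} we may replace $\varsigma$ by the sign of $H_\ell\phi(x)$, which is determined outside $B_\ell(x)$. At bounded distance from $x$, $\varsigma\phi$ is then $u_N(x)+o(1)$ plus a Dirichlet free field of $B_\ell(x)$, whose law tends to $\bP$.

Part (iii) is Lemma \ref{PDE}(iii). For (iv), Lemma \ref{FKG} bounds $\nu[\gd_x]$ by the contact probability at the center of the model in $B_{r(x)}(x)$. Apply \eqref{sharp} and Lemma \ref{PDE}(i) to that model. For $r=r(x)\ge2$ we get $\nu[\gd_x]\le Cr^{-1}(\log r)^{-1/2}$ if $h=0$, and $\nu[\gd_x]\le Cr^{-2}$ in (D). For $h=0$ and $r\ge\sqrt N$, \eqref{sharp} gives a matching lower bound. The number of sites with $r(x)=r$ is $O(N^{d-1})$, and it is of this order for $r\le N/4$. Summing over $r$ ends the proof.\qed

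\section{Proof of Theorem \ref{main2}: the fluctuation field}\label{sec:CLT}

Let $d=3$. We use Section \ref{sec:micro} with $\gep=0.09$ and $\gep_1\le10^{-4}$. Set
\[
\cD=\{x:r(x)\ge N^{0.1}\},\qquad L=L(x)=\lfloor r(x)^{0.7}\rfloor,\qquad\varpi(x)=\big(N^{0.1}/r(x)\big)^{0.6}.
\]
The function $\varpi$ will measure all errors. In the bulk it is $O(N^{-0.54})$, while the fluctuations have size $N^{-1/2}$.

Let $\phi^1,\phi^2,\dots$ be replicas, independent given $\go$. We keep the notation $\la\cdot\ra_S$ and $\nu$ for their joint laws, and write $\partial^i_y$ for the derivative in $\phi^i(y)$. To fix the sign smoothly, let $\chi(\phi)=\chi_0(N^{-3}\sum\phi)$, where $\chi_0$ is smooth, equal to $0$ on $(-\infty,0]$ and to $2$ on $[1,\infty)$. For a function $\Phi$ of $n$ replicas set
\[
\bar\Phi=\Phi\prod_{i\le n}\chi(\phi^i),\qquad\bar\nu[\Phi]=\nu[\bar\Phi].
\]
By symmetry and \eqref{rigidity}, $\bar\nu[\Phi]=\nu[\Phi(\varsigma^1\phi^1,\dots,\varsigma^n\phi^n)]$ up to a negligible error. Terms containing derivatives of $\chi$ are negligible, and so is the effect of adding a factor $\chi$ for a replica that enters only through $|\phi|$.

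We call $\Phi$ a \emph{test function} if it is $C^1$, does not depend on $\go$, and satisfies
\begin{equation}\label{test}
|\Phi|\le C,\qquad\sum_{y\in B_L(x)}G(x,y)\|\partial^i_y\Phi\|_\infty\le Cr(x)^{-0.7}\quad\text{for all }x\in\cD\text{ and all }i .
\end{equation}
Then $\bar\Phi$ is a test function too.

\subsection{Step 1: integration by parts and the cavity expansion}
Let $\cL_xF=F\cdot(-\gD\phi^1)(x)-\partial^1_xF$.

\begin{lemma}\label{IBP}
Let $r(x)\ge N^\gep$. Let $F$ be a $C^1$ function of $n$ replicas, not depending on $\go$, with $F$ and $\nabla F$ bounded by a power of $N$. Suppose that $|F|+|\partial^1_xF|\prec K$ under $\nu$, with $K\ge N^{-10}$. Then
\[
\nu[\cL_xF]=\nu_{\gL\setminus\{x\}}\Big[\gd^1_x\,\cL_xF\,\Big(-b+\bbE[\xi_x^2]\Big(\sum_{i=2}^n\gd^i_x-n\gd_x^{n+1}\Big)\Big)\Big]+O_\prec(K\sfp^3).
\]
In particular $\nu[\cL_xF]\prec Kr^{-2}$.
\end{lemma}

\begin{proof}
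Without disorder at $x$, Gaussian integration by parts gives $\la\cL_xF'\ra_{\gL\setminus\{x\}}=0$ for $F'=F\prod_{i=2}^n(1+\xi_x\gd^i_x)$. So, with $\pi=\pi_x^{\gL\setminus\{x\}}$,
\[
\la\cL_xF\ra_\gL=\frac{\xi_x}{(1+\xi_x\pi)^n}\Big\la\gd^1_x\,\cL_xF\prod_{i=2}^n(1+\xi_x\gd^i_x)\Big\ra_{\gL\setminus\{x\}}.
\]
Expand to second order in $\xi_x$ and average over $\go_x$. By \eqref{apriori} we have $\cL_xF\prec K$. By Lemma \ref{local}(c), each factor $\pi$ or $\gd^i_x$ costs $O_\prec(\sfp)$. The last claim follows from \eqref{psize}.
\end{proof}

\subsection{Step 2: replacing contacts by functions of the height}
Write $H^i=H_L\phi^i(x)$.

\begin{lemma}\label{replace}
Let $x\in\cD$ and let $\Phi$ be a test function. Let $\Xi$ be a product of $j\in\{1,2\}$ factors, belonging to distinct replicas, each of the form $\gd^i_x$ or $\gd^i_x(-\gD\phi^i)(x)$. Let $\hat\Xi$ be obtained by replacing these factors by $p(H^i)$ and $p'(H^i)$ respectively. Then
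\[
\nu_{\gL\setminus\{x\}}[\bar\Phi\,\Xi]=\nu[\bar\Phi\,\hat\Xi]+O_\prec(\sfp^jr^{-0.6}).
\]
\end{lemma}

\begin{proof}
We state all errors relative to $\sfp^j$.

\emph{Removing the disorder in $B_\ell(x)$.} Inserting a site $y\in B_\ell(x)\setminus\{x\}$ multiplies the integrand by $\prod_i(1+\xi_y\gd^i_y)/(1+\xi_y\pi_y)$, the product being over all replicas. Expand in $\xi_y$. By Lemma \ref{local}(c) each factor $\gd^i_y$ or $\pi_y$ costs $O_\prec(\sfp^{0.48})$, and the term of first order carries $\bbE\xi_y=-b$. So the total error is $O_\prec(\ell^3(|b|\sfp^{0.48}+\sfp^{0.96}))$. This is $O(r^{-0.9})$ in both regimes.

\emph{Integrating out the field in $B_\ell(x)$.} By \eqref{test} and \eqref{apriori}, setting all replicas to zero in $B_\ell(x)$ changes $\bar\Phi$ by $O_\prec(\ell r^{-0.7})$. Up to this error we may replace each factor of $\Xi$ by its conditional expectation given the field outside $B_\ell(x)$. This is $\zeta(H_\ell\phi^i(x);\gs_\ell^2)$, where $\zeta$ is $p$ or $\partial_tp$. In the second case we used that $(-\gD\phi)(x)$ is conditionally centered and has covariance $1$ with $\phi(x)$. By Lemma \ref{rigid} the integrand is now $O_\prec(\sfp^j)$. So by \eqref{TV} we can put all the disorder back, with error $O_\prec(\ell^3\sfp)$.

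\emph{From scale $\ell$ to scale $L$.} We treat one factor at a time, say that of replica $1$, and call $F$ the rest of the integrand. Let $g=G_{B_L(x)}(x,\cdot)-G_{B_\ell(x)}(x,\cdot)$. By \eqref{mvp},
\[
X:=H_\ell\phi^1(x)-H^1=(g,-\gD\phi^1).
\]
The derivative $\sum_yg(y)\partial^1_y$ sends $H^1$ to $0$ and $X$ to $g(x)=\gs_L^2-\gs_\ell^2$. For $s\in[0,1]$ put
\[
I(s)=\nu\big[F\,\zeta\big(H^1+sX;\ \gs_L^2-s^2g(x)\big)\big].
\]
Since $\zeta$ solves the heat equation $\partial_\tau\zeta=\frac12\partial_t^2\zeta$,
\[
I'(s)=\nu\big[F\big(X\partial_t\zeta-sg(x)\partial_t^2\zeta\big)\big]=\sum_yg(y)\Big(\nu[\cL_y(F\partial_t\zeta)]+\nu[\partial^1_yF\,\partial_t\zeta]\Big).
\]
By Lemma \ref{rigid}, the $t$-derivatives of $\zeta$ at this argument are $O_\prec(\sfp)$. Also $g$ is supported in $B_L(x)$, with $0\le g\le G(x,\cdot)$. So Lemma \ref{IBP} and \eqref{test} give $I'(s)\prec\sfp^j(L^2r^{-2}+r^{-0.7})$. Finally, replacing $\gs_L^2$ by $\gs^2$ costs $O_\prec(1/L)$.
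\end{proof}

\subsection{Step 3: a closed linear system}
On $\cD$ define
\[
M_N=-f'(u_N),\qquad K_N=\bbE[\xi_x^2]\,p'(u_N)^2,\qquad\cG=(-\gD+M_N)^{-1},
\]
the inverse being taken with zero boundary condition outside $\cD$. We have $K_N\le2M_N\le Cr^{-2}$, so $\cG K_N$ has norm at most $2$ on $\ell^\infty$. Set
\[
\varphi^i(x)=H_L(\phi^i-u_N)(x),\qquad\cV=\max_{x\in\cD}\bar\nu[\varphi^1(x)^2]/\varpi(x).
\]
For a test function $\Phi$ of $n$ replicas and $i\le n+1$, let
\[
A^i(y)=\bar\nu\big[\Phi\cdot(\phi^i(y)-u_N(y))\big],\qquad D^i(y)=\bar\nu[\partial^i_y\Phi].
\]

\begin{lemma}\label{linear}
Suppose that $|\Phi|\le\kappa$ w.o.p. under $\bar\nu$, with $\kappa\le C$. Then on $\gL$, for $i\le n$,
\begin{align*}
A^i-A^{n+1}&=\cG D^i+O_\prec\big((1+\kappa\cV)\varpi\big),\\
A^{n+1}&=\cG K_N\cG\sum_{j\le n}D^j+O_\prec\big((1+\kappa\cV)\varpi\big).
\end{align*}
\end{lemma}

\begin{proof}
Up to a negligible error,
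\begin{equation}\label{SD}
-\gD A^1(y)=D^1(y)+\nu[\cL_y\bar\Phi]-f(u_N(y))\bar\nu[\Phi].
\end{equation}
The last two terms are $O_\prec(r^{-2})$ by Lemma \ref{IBP}, and the same holds for the other replicas. So \eqref{mvp}, \eqref{test} and \eqref{psize} give, for $x\in\cD$,
\begin{equation}\label{HA}
\bar\nu[\Phi\varphi^i(x)]=H_LA^i(x)=A^i(x)+O_\prec(r^{-0.6}),\qquad H^i-u_N(x)=\varphi^i(x)+O(r^{-0.6}).
\end{equation}
Now combine Lemmas \ref{IBP} and \ref{replace}, noting that $\partial^1_x\bar\Phi=O(r^{-0.7})$. We get $\nu[\cL_x\bar\Phi]=\bar\nu[\Phi\Gamma]+O_\prec(r^{-2.6})$, where
\[
\Gamma=p'(H^1)\Big(-b+\bbE[\xi_x^2]\Big(\sum_{i=2}^np(H^i)-np(H^{n+1})\Big)\Big).
\]
By \eqref{rigidity} we may expand $\Gamma$ around $H^i=u_N(x)$. Recall that $V'(q)=b+q\,\bbE\xi_x^2+O(q^2)$ and $M_N=V''(p)p'^2+V'(p)p''$. This yields
\[
\Gamma=f(u_N)-M_N\varphi^1+K_N\sum_{j\le n}(\varphi^j-\varphi^{n+1})+O_\prec\Big(r^{-2.6}+r^{-2}\sum_{j\le n+1}(\varphi^j)^2\Big).
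\]
Insert this in \eqref{SD} and use \eqref{HA}. By symmetry between replicas, on $\cD$,
\begin{equation}\label{system}
(-\gD+M_N)A^i=D^i+K_N\sum_{j\le n}(A^j-A^{n+1})+O_\prec\big((1+\kappa\cV)r^{-2}\varpi\big)
\end{equation}
for $i\le n$. The equation also holds for $i=n+1$, with $D^{n+1}=0$. To see this, regard $\Phi$ as a function of $n+1$ replicas and note that $A^{n+2}=A^{n+1}$.

The barrier of Lemma \ref{PDE}(ii) gives the following. If $|(-\gD+M_N)A|\le r^{-2}\varpi$ on $\cD$ and $|A|\le1$ outside $\cD$, then $|A|\le C\varpi$ on $\gL$. By \eqref{apriori}, $A^i\prec1$ everywhere. Apply this first to $A^i-A^{n+1}-\cG D^i$, for which the sums in \eqref{system} cancel. Then substitute the result in the equation for $A^{n+1}$ and apply it again.
\end{proof}

\begin{lemma}\label{variance}
We have $\cV\prec1$.
\end{lemma}

\begin{proof}
Fix $x_0\in\cD$. Let $\Phi=\tau(\varphi^1(x_0))$, where $\tau$ is smooth with compact support and $\tau(s)=s$ on $[-1,1]$. Then $|\partial^1_y\Phi|\le C\mu_{L(x_0)}(y-x_0)$. The sum in \eqref{test} is therefore $O(1/L(x_0))$, and it vanishes unless $r(x)\asymp r(x_0)$. So $\Phi$ is a test function, and $|\cG D^1|\le C/L(x_0)$.

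By \eqref{rigidity} we can take $\kappa=N^{-c}$ in Lemma \ref{linear}, for some $c>0$. Up to a negligible error,
\[
\bar\nu[\varphi^1(x_0)^2]=H_LA^1(x_0)\prec(1+N^{-c}\cV)\varpi(x_0).
\]
Hence $\cV\prec1+N^{-c}\cV$. As $\cV$ is finite, $\cV\prec1$.
\end{proof}

\subsection{Step 4: identification of the limit}
Let $g_N=N^{-5/2}g(\cdot/N)$. The functions $z\mapsto N^{1/2}\cG g_N(Nz)$ are bounded by $C\dist(z,\partial Q)$, because $\cG\le G_\gL$ entrywise. They are locally equicontinuous by the gradient estimate. By Lemma \ref{PDE}(iii) and the maximum principle they converge to $\cC g$. Moreover $N^2K_N(Nz)$ tends to $\rho_\theta(z)^2$ in (C) and to $0$ in (D). By dominated convergence,
\[
(g_N,\cG g_N)\to s_1^2:=\int_Qg\,\cC g,\qquad
(g_N,\cG K_N\cG g_N)\to s_2^2:=\begin{cases}\int_Q(\rho_\theta\,\cC g)^2&\text{in (C)},\\0&\text{in (D)}.\end{cases}
\]

Let $X_N^i$ be $X_N(g)$ evaluated on the $i$-th replica. The function
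\[
\Phi_t=\exp\Big(\ii\sum_{i\le n}t_i\,(g_N,\phi^i-u_N)\Big)
\]
is a test function, with $D^i=\ii t_i\bar\nu[\Phi_t]g_N$. Since $(|g_N|,\varpi)=O(N^{-0.04})$, Lemmas \ref{linear} and \ref{variance} give
\[
\partial_{t_i}\bar\nu[\Phi_t]=\ii(g_N,A^i)=-\Big(s_1^2t_i+s_2^2\sum_jt_j\Big)\bar\nu[\Phi_t]+o(1),
\]
locally uniformly in $t$. Integrating, we find that under $\nu$
\begin{equation}\label{replicalimit}
(X^i_N)_{i\ge1}\Longrightarrow(X^i)_{i\ge1}=(\bar X+s_1\cN^i)_{i\ge1}.
\end{equation}
Here $\bar X$ is a centered Gaussian variable of variance $s_2^2$, and the $\cN^i$ are standard Gaussian variables, all independent.

It remains to identify $\bar X$ as a function of the disorder. Set $Y_N=0$ in (D) and $Y_N=-W_N(\rho_\theta\,\cC g)$ in (C). Let $(Y,X^1,X^2,\dots)$ be a subsequential limit in law of $(Y_N,X^1_N,X_N^2,\dots)$. We claim that $Y=\bar X$, where $\bar X$ is the $L^2$ limit of $n^{-1}\sum_{i\le n}X^i$. This is clear in (D).

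In (C), take $n=1$ and $x/N$ in a compact subset of $Q$. Expand $(1+\xi_x\gd^1_x)/(1+\xi_x\pi)$ as in Lemma \ref{IBP}. Then use Lemma \ref{replace}, a Taylor expansion, \eqref{HA} and Lemma \ref{variance}:
\begin{align*}
\bar\nu[(\xi_x+b)\Phi_t]&=\Var(\xi_x)\,\nu_{\gL\setminus\{x\}}\big[\bar\Phi_t\,(\gd^1_x-\gd^2_x)\big]+O_\prec(N^{-2})\\
&=\Var(\xi_x)\,p'(u_N(x))\,(A^1-A^2)(x)+O_\prec(N^{-1.54}).
\end{align*}
By Lemma \ref{linear}, $A^1-A^2=\ii t\,\bar\nu[\Phi_t]\,\cG g_N+O_\prec(N^{-0.54})$. Also $\xi_x+b=e^h(e^{\gb\go_x-\lambda(\gb)}-1)$ and $N\sqrt v\,p'(u_N(Nz))\to-\rho_\theta(z)$. Summing over $x$, we get for $k\in C_c(Q)$
\[
\bar\nu[W_N(k)\Phi_t]=-\ii t\,\bar\nu[\Phi_t]\int_Qk\,\rho_\theta\,\cC g+o(1).
\]
This extends to bounded continuous $k$ by approximation in $L^2$. With $k=-\rho_\theta\,\cC g$ it gives $E[Ye^{\ii tX^i}]=\ii ts_2^2E[e^{\ii tX^i}]$ for every $i$. So $E[YX^i]=s_2^2$, and hence $E[Y\bar X]=s_2^2$. Since $E[Y^2]=E[\bar X^2]=s_2^2$, we conclude that $Y=\bar X$.

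By \eqref{replicalimit}, $(X^1_N-Y_N,X^2_N-Y_N)$ therefore converges in law to $(s_1\cN^1,s_1\cN^2)$. So the random variable $\bE_{N,\go}[e^{\ii(X_N(g)-Y_N)}]$ has mean tending to $e^{-s_1^2/2}$ and second absolute moment tending to $e^{-s_1^2}$. It converges to $e^{-s_1^2/2}$ in $L^2(\bbP)$, which proves Theorem \ref{main2}.\qed

\appendix
\section{Technical estimates}

\subsection{Inequalities for Gaussian and indicator variables}
We use three published inequalities.

\emph{Hypercontractivity} \cite{Ne}. If $(X,X')$ is Gaussian with correlation in $[0,\varrho]$, then $P(X\in A,X'\in A')\le(P(X\in A)P(X'\in A'))^{1/(1+\varrho)}$. For $y\ne0$, $G(0,y)/\gs^2$ is at most the return probability of the walk, which is less than $0.341$ for every $d\ge3$. So if a Gaussian field has covariances between $0$ and $G$, and variances close enough to $\gs^2$ at two sites $y\ne z$, then whatever its mean,
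\begin{equation}\label{hyper}
E[\gd_y\gd_z]\le(E[\gd_y]E[\gd_z])^{0.74}.
\end{equation}

\emph{Suen's inequality}, in Janson's form \cite{J}. Let $(I_y)$ be finitely many indicators on the vertices of a graph, such that disjoint families joined by no edge are independent. With $\epsilon=\max_y\sum_{z\sim y}E[I_z]$,
\begin{equation}\label{suen}
P(\text{all }I_y=0)\le\exp\Big(-\sum_yE[I_y]+e^{2\epsilon}\sum_{\text{edges }\{y,z\}}E[I_yI_z]\Big).
\end{equation}

\emph{Vitale's inequality} \cite{V}. For a finite centered Gaussian family $(X_k)$,
\begin{equation}\label{vitale}
E\exp\max_k\big(X_k-\tfrac12\Var X_k\big)\le\exp E\max_kX_k .
\end{equation}

We also need the following elementary bound.

\begin{lemma}\label{few}
For every integer $k$ there is $\kappa=\kappa(k,d)$ with the following property. Let $\psi$ be a centered Gaussian field on $B\subset\bbZ^d$ with covariances at most $G$, and let $t>0$ satisfy $|B|\le e^{t^2/8\gs^2}$. Then the probability that $\psi\le-t$ at more than $\kappa$ sites is at most $e^{-kt^2/8\gs^2}$.
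\end{lemma}

\begin{proof}
Choose $j$ with $kG(0,y)\le\gs^2$ for $|y|_\infty\ge j$, and let $\kappa=k(2j)^d$. Among any $\kappa$ sites there are $k$ at mutual distance at least $j$. The sum of $\psi$ over $k$ such sites has variance at most $2k\gs^2$. A union bound gives $|B|^ke^{-kt^2/4\gs^2}$.
\end{proof}

\subsection{The effective equation}
Recall that $M_N=-f'(u_N)$. The barrier in a ball used below is the classical one of Keller and Osserman \cite{Ke,Os}.

\begin{lemma}\label{PDE}
In both regimes $0\le u_N\le C\sqrt{\log N}$, and there is $r_0$ such that the following holds for large $N$, with $r=r(x)$.
\begin{enumerate}
\item[(i)] If $r\ge r_0$, then $M_N(x)\asymp r^{-2}$ and $0\le f(u_N(x))\le Cr^{-2}$. Also $p(u_N(x))\asymp r^{-1}(\log r)^{-1/2}$ in {\rm(C)} and $p(u_N(x))\asymp r^{-2}(\log r)^{-1}$ in {\rm(D)}. In {\rm(C)}, if $u_N^0$ is the solution for $h=0$, then $|u_N-u^0_N|\le C|h|\,r\log(eN/r)$.
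\item[(ii)] There is a function $\Theta\asymp r^{-0.6}$ on $\gL$ with $(-\gD+M_N)\Theta\ge cr^{-2.6}$ wherever $r\ge r_0$.
\item[(iii)] Problem \eqref{rho} has a unique solution, and $\rho_\theta\asymp1/\dist(\cdot,\partial Q)$. Theorem \ref{main1}{\rm(iii)} holds, and $N^2M_N(Nz)\to M(z)$ locally uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{(i) for $h=0$ and in {\rm(D)}.} Here $f$ does not depend on $N$. Let $j=2$ if $h=0$ and $j=1$ in (D). As $t\to\infty$ we have $p^{(k)}(t)\sim(-t/\gs^2)^kp(t)$. Hence $f(t)\asymp tp(t)^j$ and $f^{(k)}(t)\sim(-\gamma)^kf(t)$ for $k\le3$, where $\gamma=jt/\gs^2$.

For very negative $w$ define $\cU(w)$ by $-f'(\cU(w))=e^w$. As $w\to-\infty$ we have $\cU'\sim-1/\gamma$, $\cU''=o(1/\gamma)$ and $f(\cU)\sim e^w/\gamma$. So a lattice function $w$ with $|\nabla w|^2\le Ce^w$ satisfies, on $\{w\le w_0\}$,
\begin{equation}\label{subsuper}
\gamma\big(-\gD\,\cU(w)-f(\cU(w))\big)=\gD w-(1+o(1))e^w,
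\end{equation}
where $o(1)$ refers to $w_0\to-\infty$.

Let $r_1,\dots,r_{2d}$ be the distances to the faces of the box. Take $e^w=\frac32(r_i+C)^{-2}$ with $C$ large. By \eqref{subsuper}, $\cU(w)$ is a positive supersolution. Hence $u_N\le C\sqrt{\log N}$, and $M_N\ge1.4\,r^{-2}$ for large $r$.

For the opposite bound, first note that $u_N(x)\to\infty$ as $r\to\infty$. Indeed, for fixed $A$ and large $r$, the multiple of $G_{B_r(x)}1$ with maximum $A$ is a subsolution, and its value at $x$ is at least $cA$. Now let $s=r/2$ and
\[
e^{w(y)}=\frac{20d\,s^2}{(s^2-|y-x|_2^2)^2}\qquad\text{for }|y-x|_2<s.
\]
If $w_0$ is very negative then $\gD w\le e^w/2$ on $\{w\le w_0\}$, so $\cU(w)$ is a subsolution there. On the outer boundary of this set, $\cU(w)\le\cU(w_0)\le u_N$ if $r$ is large. Hence $M_N(x)\le80d\,r^{-2}$. The bounds on $f(u_N)$ and $p(u_N)$ follow from $M_N\asymp u_N^2\,p(u_N)^j$.

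\emph{(i) for $\theta\ne0$.} Let $f_0$ be the function $f$ for $h=0$. We claim that $|f-f_0|(u_N^0)\le C|h|/r$. On $[t_0,t_\star]$ we have $|f-f_0|\le C|h||p'|$, and $|p'(u^0_N)|\le C/r$. The value $u_N^0(x)$ is below $t_0$ only for bounded $r$. It exceeds $t_\star$ by at most $C(\log N)^{-1/2}$, and in that range both functions are $O(|h|/N)$. This proves the claim.

Since $f$ is decreasing, the maximum principle gives $|u_N-u_N^0|\le C|h|\,G_\gL(1/r)$. The function $r\log(eN/r)$ equals $\min_ir_i\log(eN/r_i)$, so minus its Laplacian is at least $1/r$. This proves the stated bound on $u_N-u_N^0$.

It follows that $p(u_N)/p(u_N^0)=\exp\big(O(\frac rN\log\frac{eN}r)\big)$ for $r\ge r_0$. Also $u_N\le t_\star$, so both terms of $M_N=V''(p)p'^2+V'(p)p''$ are non-negative, and $|h|/p(u_N)\le Cr/N$. This gives (i). It also gives $M_N\ge r^{-2}$ for $r_0\le r\le cN$, if $c$ is small.

\emph{(ii).} Take $\Theta=\sum_ir_i^{-0.6}+AN^{-0.6}$. For large $r$ we have $\gD\Theta\le0.97\,r^{-2}\sum_ir_i^{-0.6}$. This suffices where $M_N\ge r^{-2}$. Where $r\ge cN$ it suffices to take $A$ large.

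\emph{(iii).} In (C), define $u^*>0$ by $p(u^*)=\alpha_N$, and let $w_N=(u^*-u_N)u^*/\gs^2$. By (i), on compact subsets of $Q$ the function $w_N(N\cdot)$ is bounded, $p(u_N)\sim\alpha_Ne^{w_N}$, and
\[
N^2\gD w_N=e^{2w_N}-\theta e^{w_N}+o(1),\qquad N^2M_N=2e^{2w_N}-\theta e^{w_N}+o(1).
\]
Here we used $v\alpha_N^2(u^*/\gs^2)^2\sim N^{-2}$. By the gradient estimate $w_N(N\cdot)$ is locally equicontinuous. For any limit point $w$, the function $e^w$ solves \eqref{rho}, and it is comparable to $1/\dist(\cdot,\partial Q)$ by (i).

In (D), take $p(u^*)=\gs^2/(2bN^2\log N)$. Then $N^2\gD w_N$ and $N^2M_N$ both equal $2e^{w_N}+o(1)$, so $e^{w/2}$ solves \eqref{rho} with $\theta=0$.

It remains to prove uniqueness. Center $Q$ at the origin and let $\rho,\rho'$ be two solutions. For $s<1$ set $\tilde\rho(z)=s\rho'(sz)$ if $\theta\ge0$, and $\tilde\rho(z)=s^2\rho'(sz)$ if $\theta<0$. Then $\tilde\rho$ is bounded and $\gD\log\tilde\rho\ge\tilde\rho^2-\theta\tilde\rho$. The function $\log(\tilde\rho/\rho)$ attains its maximum inside $Q$. If the maximum were positive, the Laplacian would be positive there, because $\tilde\rho>\rho\ge\theta$. This is impossible, so $\tilde\rho\le\rho$. Letting $s\to1$ gives $\rho'\le\rho$, and the two solutions coincide by symmetry.
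\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ} K.~S.~Alexander and N.~Zygouras, \emph{Path properties of the disordered pinning model in the delocalized regime}, Ann. Appl. Probab. \textbf{24} (2014), 599--615.

\bibitem{BG} D.~Bertacchi and G.~Giacomin, \emph{Enhanced interface repulsion from quenched hard-wall randomness}, Probab. Theory Related Fields \textbf{124} (2002), 487--516.

\bibitem{BDZ} E.~Bolthausen, J.-D.~Deuschel and O.~Zeitouni, \emph{Entropic repulsion of the lattice free field}, Comm. Math. Phys. \textbf{170} (1995), 417--443.

\bibitem{CSZ} F.~Caravenna, R.~Sun and N.~Zygouras, \emph{Polynomial chaos and scaling limits of disordered systems}, J. Eur. Math. Soc. \textbf{19} (2017), 1--65.

\bibitem{CP} A.~Chiarini and E.~Pasqui, \emph{Hard wall repulsion for the discrete Gaussian free field in random environment on $\bbZ^d$, $d\ge3$}, arXiv:2510.24562.

\bibitem{CM} L.~Coquille and P.~Mi\l o\'s, \emph{A note on the discrete Gaussian free field with disordered pinning on $\bbZ^d$, $d\ge2$}, Stochastic Process. Appl. \textbf{123} (2013), 3542--3559; arXiv:1207.5983.

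\bibitem{D} J.-D.~Deuschel, \emph{Entropic repulsion of the lattice free field. II. The $0$-boundary case}, Comm. Math. Phys. \textbf{181} (1996), 647--665.

\bibitem{DG} J.-D.~Deuschel and G.~Giacomin, \emph{Entropic repulsion for the free field: pathwise characterization in $d\ge3$}, Comm. Math. Phys. \textbf{206} (1999), 447--462.

\bibitem{EL} P.~Erd\H os and L.~Lov\'asz, \emph{Problems and results on $3$-chromatic hypergraphs and some related questions}, in: Infinite and Finite Sets, North-Holland, 1975, 609--627.

\bibitem{FV} S.~Friedli and Y.~Velenik, \emph{Statistical Mechanics of Lattice Systems}, Cambridge University Press, 2017.

\bibitem{GL1} G.~Giacomin and H.~Lacoin, \emph{Pinning and disorder relevance for the lattice Gaussian free field}, J. Eur. Math. Soc. \textbf{20} (2018), 199--257.

\bibitem{GL2} G.~Giacomin and H.~Lacoin, \emph{The disordered lattice free field pinning model approaching criticality}, Ann. Probab. \textbf{50} (2022); arXiv:1912.10538.

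\bibitem{GPPS} T.~S.~Gunaratnam, C.~Panagiotis, R.~Panis and F.~Severo, \emph{Random tangled currents for $\varphi^4$: translation invariant Gibbs measures and continuity of the phase transition}, arXiv:2211.00319.

\bibitem{Harris} A.~B.~Harris, \emph{Effect of random defects on the critical behaviour of Ising models}, J. Phys. C \textbf{7} (1974), 1671--1692.

\bibitem{J} S.~Janson, \emph{New versions of Suen's correlation inequality}, Random Structures Algorithms \textbf{13} (1998), 467--483.

\bibitem{Ke} J.~B.~Keller, \emph{On solutions of $\gD u=f(u)$}, Comm. Pure Appl. Math. \textbf{10} (1957), 503--510.

\bibitem{KS} A.~Korzhenkova and A.~Sep\'ulveda, \emph{Vector-valued Gaussian free field conditioned to avoid a ball: entropic repulsion of the norm and freezing of spins}, arXiv:2509.21538.

\bibitem{La} H.~Lacoin, \emph{Pinning and disorder relevance for the lattice Gaussian free field II: the two dimensional case}, arXiv:1512.05240.

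\bibitem{LO} P.~Lammers and S.~Ott, \emph{Delocalisation and absolute-value-FKG in the solid-on-solid model}, arXiv:2101.05139.

\bibitem{LL} G.~F.~Lawler and V.~Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.

\bibitem{Ne} E.~Nelson, \emph{The free Markoff field}, J. Funct. Anal. \textbf{12} (1973), 211--227.

\bibitem{Os} R.~Osserman, \emph{On the inequality $\gD u\ge f(u)$}, Pacific J. Math. \textbf{7} (1957), 1641--1647.

\bibitem{T} M.~Talagrand, \emph{Mean Field Models for Spin Glasses, Volume I}, Springer, 2011.

\bibitem{V} R.~A.~Vitale, \emph{The Wills functional and Gaussian processes}, Ann. Probab. \textbf{24} (1996), 2172--2178.

\end{thebibliography}

\end{document}
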